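\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem*{out}{Outline}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F_2}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}
\title[Embeddings, links and Hilbert's tenth problem]{Embeddings of closed manifolds, links and Hilbert's tenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

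\begin{abstract}
Fix $q\ge 3$ and $m\ge 2q+51$. From an integer polynomial we construct a closed smooth $m$-manifold. It embeds smoothly in $\R^{m+q}$ if the polynomial has a rational zero, and otherwise it does not even Poincar\'e embed. Combined with the recent solution of Hilbert's tenth problem over $\Q$, this shows that embeddability of closed manifolds in Euclidean space is undecidable in every codimension at least three, in the smooth, piecewise linear and topological categories. This answers questions left open by Manin and Weinberger. The range of dimensions is optimal up to the additive constant.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Background}
Fix integers $m$ and $q\ge 3$, and consider the problem of deciding whether a given compact $m$-manifold embeds in $\R^{m+q}$. In the metastable range $m\le 2q-3$ there is an algorithm, by work of \v Cadek, Kr\v c\'al and Vok\v r\'inek \cite{CKV} (see \cite[\S1.2]{MW}).

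Manin and Weinberger \cite{MW} proved that smooth embeddability of manifolds \emph{with boundary} is undecidable when $q$ is even and $m\ge 10q+1$. They deduce this from a result about smooth immersions. As they point out, their method cannot work for closed manifolds, and their examples always embed piecewise linearly. This leaves two questions.

\begin{ques}\label{q1}
Is it decidable whether a closed manifold embeds in a given Euclidean space?
\end{ques}

\begin{ques}\label{q2}
Is PL, or topological, embeddability of manifolds decidable in codimension at least three?
\end{ques}

Immersion theory cannot supply a negative answer to the second question, since PL immersibility is decidable in these codimensions \cite{MW}.

For simplicial complexes, embeddability outside the metastable range is NP-hard \cite{MTW}. Filakovsk\'y, Wagner and Zhechev \cite{FWZ} proposed a proof of undecidability in which linking numbers serve as the unknowns of a Diophantine system, following the encoding of \cite{CKMVW}. Skopenkov \cite{Sk} found a gap: the complex of Segal and Spie\.z \cite{SS} on which the argument rests forces a linking number to be odd, whereas the argument needs it to be $\pm1$. That complex is highly singular, so it is not available for manifolds in any case.

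We will answer both questions by working with Poincar\'e embeddings.

\subsection{Poincar\'e embeddings; the first main result}
Let $M$ be a closed connected $m$-manifold and set $n=m+q$. A spherical fibration has \emph{rank $q$} if its fiber is a homotopy $(q-1)$-sphere.

\begin{defn}
A \emph{Poincar\'e embedding} of $M$ in $S^n$ consists of a rank $q$ spherical fibration $\zeta$ over $M$, a map from its total space $S(\zeta)$ to a space $C$, and a homotopy equivalence between $S^n$ and the homotopy pushout of
\[
M\longleftarrow S(\zeta)\longrightarrow C .
\]
The collapse map $S^n\to M^\zeta$ to the Thom space is required to be a normal invariant, that is, to carry $[S^n]$ to a fundamental class of $M$.
\end{defn}

\begin{bigthm}\label{thmA}
Let $q\ge 3$ and $m\ge 2q+51$. There is an algorithm which assigns to each polynomial $f$ with integer coefficients, in any number of variables, a closed connected smooth $m$-manifold $M_f$ such that the following are equivalent:
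\begin{enumerate}
\item $f$ has a rational zero;
\item $M_f$ embeds smoothly in $\R^{m+q}$;
\item $M_f$ embeds topologically in $\R^{m+q}$;
\item $M_f$ embeds piecewise linearly in $\R^{m+q}$;
\item $M_f$ has a Poincar\'e embedding in $S^{m+q}$.
\end{enumerate}
If $q\ne4$ then $M_f$ is simply connected. If $q=4$ then $\pi_1(M_f)=\Z/2$.
\end{bigthm}

A recent preprint of OpenAI \cite{O} proves that no algorithm decides whether a polynomial with integer coefficients has a rational zero. Theorem \ref{thmA} does not depend on that result. Together they give the following.

\begin{bigcor}\label{corB}
Let $q\ge3$ and $m\ge 2q+51$. No algorithm decides whether a closed smooth $m$-manifold embeds in $\R^{m+q}$. This holds for smooth, PL and topological embeddings alike. If $q\neq4$, it holds for simply connected manifolds.
\end{bigcor}

\begin{rems}
(1). The obstruction is a homotopy invariant of $M_f$ and does not involve Pontryagin classes. This is why neither the category nor the parity of $q$ matters.

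\smallskip\noindent
(2). In view of \cite{CKV}, the only dimensions left open in codimension $q\ge3$ are $2q-2\le m\le 2q+50$. We have not tried to minimize the constant. We do not know whether simply connected examples exist for $q=4$.

\smallskip\noindent
(3). Smooth manifolds may be presented as in \cite[\S2.2]{MW}. For the PL and topological problems a triangulation suffices.
\end{rems}

\subsection{The link; the second main result}\label{subsec:link}
The term ``link'' comes from Klein's analysis \cite{K} of a construction of Browder \cite{B}. If $\zeta$ has a section, then the mapping cone of the section desuspends $M^\zeta$, and an unstable normal invariant makes this desuspension the complement of a Poincar\'e embedding. Klein shows that an embedding arises in this way precisely when its \emph{link}, the push-off $M\to C$, is null homotopic. He then analyzes such embeddings using the Goodwillie tower of the identity.

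We need manifolds of the opposite kind, which embed but only with nontrivial link. The following numerical version of the link requires no section. Put $l=q-1$, and let $\Z^w$ be the orientation system of $M$. Given a Poincar\'e embedding, restriction to $S(\zeta)$ followed by integration along the fiber is an isomorphism
\begin{equation}\label{eq:alex}
\pi_!\colon H^i(C;\Z)\xrightarrow{\ \cong\ }H^{i-l}(M;\Z^w),\qquad 0<i<n-1 .
\end{equation}
Indeed, it is the coboundary of the pair $(S^n,C)$ composed with the Thom isomorphism. The same holds with coefficients in $\Q$ or $\F$.

Fix $a\in H^\alpha(M;\Z^w)$ with $2\le\alpha<m$. Set $\gamma=\alpha+l$, and let $\hat a\in H^\gamma(C;\Z)$ correspond to $a$. Suppose $g\colon Y\to M$ is a map with $Y$ a $(\gamma-1)$-connected space. The Gysin sequence shows that $H^\gamma(Y)\to H^\gamma(S(g^*\zeta))$ is an isomorphism. Hence $\hat a$ determines a class
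\[
\lambda(g)\in H^\gamma(Y;\Z),
\]
which we call the \emph{link} of $g$. It is natural in $Y$ and depends only on the free homotopy class of $g$. When $Y=S^\gamma$ it is an integer, the linking number of $g$ with a cycle dual to $a$.

\begin{bigthm}\label{thmC}
Let $q\ge3$ and $m\ge2q+51$. There are a closed connected smooth $m$-manifold $M_0\subset S^{m+q}$, a class $a$ as above, and a map $s\colon S^\gamma\to M_0$, such that $\lambda(s)$ is odd for every Poincar\'e embedding of $M_0$ in $S^{m+q}$.
\end{bigthm}

We construct $M_0$ by an analogue of the Browder construction for bundles without a section. The parity of the link is forced by a stable Hopf invariant, which takes values in the quadratic layer of the Goodwillie tower. Theorem \ref{thmA} then follows by using links as unknowns, as in \cite{FWZ}. The equations come from the cohomology ring of the complement, a method that goes back to Massey \cite{Ma}. They are homogeneous, and the role of $s$ is to exclude the zero solution.

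\begin{out}
Notation and two elementary lemmas are in \S\ref{sec:prelim}. The analogue of the Browder construction is in \S\ref{sec:browder}. We prove Theorem \ref{thmC} in \S\ref{sec:C}, construct $M_f$ in \S\ref{sec:Mf}, and prove Theorem \ref{thmA} in \S\ref{sec:A}.
\end{out}

\section{Preliminaries}\label{sec:prelim}

\subsection{Dimensions}
From now on $q\ge3$, $m\ge 2q+51$, $l=q-1$ and $n=m+q$. Choose $\alpha\in\{11,12,13,14\}$ so that $\gamma=l+\alpha$ is congruent to $2$, $4$ or $6$ modulo $8$. Then $\gamma$ is even, $\pi_\gamma(SO)=0$, and
\begin{equation}\label{eq:dims}
m\ge 2\gamma+\alpha+11,\qquad n\ge 3\gamma+12 .
\end{equation}

\subsection{Spherical fibrations}
Thom classes are denoted by $U$. We use two standard facts. First, a spherical fibration over a closed manifold that admits a normal invariant is stably fiber homotopy equivalent to the normal bundle \cite{Sp}, \cite{Wp}. Second, let $G_q$ be the monoid of self-equivalences of $S^{q-1}$ and let $G$ be its stabilization. Then $G/G_q$, which classifies stably trivialized spherical fibrations of rank $q$, is $l$-connected \cite{H}.

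\subsection{A Steenrod operation}
Let $Q_i$ denote the Milnor primitives. They are commuting derivations of mod $2$ cohomology, $Q_i$ has degree $2^{i+1}-1$, and $Q_ix=x^{2^{i+1}}$ when $x$ has degree one. Define a group $H$ and an operation $\Theta$ by the table
\[
\begin{array}{c|ccc}
 & q=3 & q=4 & q\ge5\\ \hline
H & SO(2) & O(2) & SO(4)\\
\Theta & \Sq^2 & Q_1Q_0 & Q_2Q_1
\end{array}
\]
Let $R$ be a finite $10$-skeleton of $BH$. Let $\eta$ be the rank $l$ bundle over $R$ obtained by adding a trivial bundle to the universal one, and let $F=R^\eta$ be its Thom space. Then $F$ is $(l-1)$-connected and has dimension at most $l+10$. The group $H^l(F;\F)$ is generated by the Thom class, which we call $\iota$. Let $A\cong S^l$ be the bottom cell of $F$.

\begin{lem}\label{lem:theta}
$\Theta\iota\ne0$.
\end{lem}

\begin{proof}
Since $\Theta$ has degree at most $10$, it suffices to show that $\Theta$ is nonzero on the top Stiefel--Whitney class of some $H$-bundle. For $SO(2)$, use the Hopf bundle over $\CP^\infty$. For $O(2)$, use the product of two line bundles; here $Q_1Q_0(xy)=x^2y^4+x^4y^2$. For $SO(4)$, use the sum of three line bundles over $(\RP^\infty)^3$ and their tensor product. Its top class is $xyz(x+y+z)=Q_0(xyz)$, and $Q_2Q_1Q_0(xyz)$ contains the monomial $x^2y^4z^8$.
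\end{proof}

\subsection{Equations}

\begin{lem}\label{lem:system}
From an integer polynomial $f$ one can compute a finite system $\mathcal S_f$ of equations of the forms
\[
z_i+z_j=z_k\qquad\text{and}\qquad z_iz_j=z_0z_k
\]
with the following properties. If $f$ has a rational zero, then $\mathcal S_f$ has an integer solution with $z_0=1$. If $\mathcal S_f$ has a rational solution with $z_0\ne0$, then $f$ has a rational zero.
\end{lem}

\begin{proof}
Let $\bar f(y,t)$ be the homogenization of $f$, and consider
\[
\bar f(y,t)=0,\qquad t=1+w_1^2+w_2^2+w_3^2+w_4^2 .
\]
A rational zero of $f$ gives an integer solution, by clearing denominators and applying the four squares theorem. A rational solution has $t\neq0$, so it gives a rational zero of $f$. Now introduce a variable for each intermediate sum, difference and product, and write $z_0$ for the constant $1$. The condition $z_i=0$ is expressed by $z_i+z_i=z_i$. The resulting equations are homogeneous, so a solution with $z_0\ne0$ can be divided by $z_0$.
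\end{proof}

We include in $\mathcal S_f$ the vacuous equations $z_iz_0=z_0z_i$. They will make $M_f$ connected.

\section{The Browder construction without a section}\label{sec:browder}

Let $K$ be a connected finite complex with finite fundamental group, and let $\nu$ be a rank $q$ vector bundle over $K$. Let $\varphi\colon S(\nu)\to W$ be a map to a $2$-connected finite complex, and set
\[
X=D(\nu)\cup_\varphi W .
\]
We regard $W$ as a first approximation to a complement. The space $X$ is $2$-connected, since $q\ge 3$.

\begin{prop}\label{prop:browder}
Let $T\subset K$ be a subcomplex of dimension at most $r$, where $r\ge3$ and $m\ge 2r+1$. Assume that the zero section $T\to X$ is null homotopic. Then there are a closed connected smooth $m$-manifold $M\subset S^n$ and a map $\kappa\colon M\to K$ such that
\begin{itemize}
\item $\kappa$ is an isomorphism on $\pi_1$, and $\kappa^*\nu$ is the normal bundle of $M$;
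\item the inclusion $T\to K$ factors through $\kappa$ up to homotopy;
\item $H_j(M)=0$ for $r<j<m-r$, with any local coefficients.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: the complement.}
Let $\tilde K$ and $\tilde W$ be the homotopy fibers of $K\to X$ and $W\to X$, and write $\nu$ also for its pullbacks. The homotopy fiber of $S(\nu)\to X$ is $\tilde S=S(\nu|\tilde K)$. Homotopy pushouts are preserved by base change, so the homotopy pushout $\tilde X$ of $\tilde K\leftarrow\tilde S\to\tilde W$ is contractible.

We have $\pi_1\tilde K=\pi_1K$. All three spaces have finite fundamental groups and finitely generated homotopy groups, so they have CW models with finite skeleta \cite{Wf}. Using a mapping cylinder, we may assume that $\tilde W$ is obtained from $\tilde S$ by attaching finitely many cells of each dimension.

Let $J$ be the $r$-skeleton of $\tilde K$. By hypothesis $T\to K$ lifts to $\tilde K$, and hence to $J$. The inclusion $S(\nu|J)\to\tilde S$ is $r$-connected. We may therefore attach the cells of $(\tilde W,\tilde S)$ of dimension at most $r$ to $S(\nu|J)$ instead, obtaining a space $C'$. We may also assume that the $(r+1)$-cells of $(\tilde W,\tilde S)$ are attached to $C'$.

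The space $X'=D(\nu|J)\cup C'$ has the homotopy type of a finite $r$-complex, and $\tilde X$ is obtained from it by attaching cells of dimension greater than $r$. So $X'$ is $(r-1)$-connected, and $H_r(X')$ is a free abelian group generated by the attaching maps of the $(r+1)$-cells. Each of these maps factors through $C'$ up to homotopy. For a cell of $\tilde W$ we have just arranged this. For a cell of $\tilde K$ it holds because $\nu$ is trivial over the cell, so that the attaching map lifts to $S(\nu|J)$.

Thus $\pi_r(C')\to H_r(X')$ is onto. Attach $(r+1)$-cells to $C'$ along lifts of a basis. The resulting space $C$ is built from $S(\nu|J)$ with finitely many cells of dimension at most $r+1$, and $D(\nu|J)\cup C$ is contractible.

\emph{Step 2: thickening.}
Choose a compact smooth $(m+1)$-manifold $V\simeq J$, with handles of index at most $r$, whose stable normal bundle is $\nu$ \cite{Wt}. The disk bundle $D(\nu|V)$ is a parallelizable $(n+1)$-manifold with boundary $S(\nu|V)\cup D(\nu|\partial V)$.

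Attach one handle for each cell of $(C,S(\nu|J))$, always along the part of the boundary outside $D(\nu|\partial V)$. This is possible for the usual reasons. At each stage, that part of the boundary maps to the portion of $C$ already built by an $(n-r-1)$-connected map. The next attaching sphere has dimension at most $r<n/2$, so it can be embedded there. Its normal bundle is trivial, and it can be framed so that the parallelization extends over the handle \cite[\S\S5--6]{KM}.

The result is a compact contractible $(n+1)$-manifold with handles of index at most $r+1\le n-2$. Its boundary is simply connected, so it is diffeomorphic to $D^{n+1}$ by the $h$-cobordism theorem. The boundary contains $M=\partial V$, with normal bundle $\nu$. Let $\kappa$ be the composite $M\to V\simeq J\to K$. The remaining assertions hold because $M\to V$ is $(m-r)$-connected.
\end{proof}

Note that $\Sigma C\simeq J^\nu$. So $C$ plays the part of the preferred desuspension of the Thom space in \cite{K}, although $\nu$ need not have a section.

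\section{Proof of Theorem \ref{thmC}}\label{sec:C}

In this section homology and cohomology have coefficients in $\F$ unless stated otherwise.

\subsection{A Hopf invariant}
Let $\RP_l^\infty=\RP^\infty/\RP^{l-1}$, with cohomology generators $x^i$ for $i\ge l$. The next lemma is a form of the geometric Hopf invariant of Crabb and Ranicki \cite{CR}. Our use of it is close in spirit to the secondary operations on the Thom class studied by Mahowald and Peterson \cite{MP}.

\begin{lem}\label{lem:hopf}
Let $\zeta$ be a stably trivialized spherical fibration of rank $q$ over $Y$. There is a stable map $h\colon S(\zeta)_+\to\RP_l^\infty$, natural up to homotopy in these data, such that $u=h^*(x^l)$ is nonzero on each fiber.
\end{lem}

\begin{proof}
It suffices to treat the universal case $Y=G/G_q$. Let $\epsilon$ be the sign representation of $\Sigma_2$. In genuine $\Sigma_2$-spectra, smash the cofiber sequence $S^{-\epsilon}\to S^0\to(\Sigma_2)_+$ with $S^{q\epsilon}$ and take fixed points. This gives a fiber sequence
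\begin{equation}\label{eq:fixed}
S^l\longrightarrow (S^{l\epsilon})^{\Sigma_2}\longrightarrow (S^{q\epsilon})^{\Sigma_2}\longrightarrow S^q ,
\end{equation}
in which the first map is the transfer and the last forgets the action. The tom Dieck splitting provides a retraction $(S^{l\epsilon})^{\Sigma_2}\to\Sigma^\infty\RP_l^\infty$, which carries the transfer to the inclusion of the bottom cell, up to sign.

Let $L$ be a fiber of $\zeta$, and let $SL$ be its unreduced suspension, with poles $0$ and $\infty$ and based at $\infty$. The trivialization identifies $SL$ stably with $S^q$. Its smash square identifies $SL\wedge SL$ equivariantly with $S^q\wedge S^{q\epsilon}$. The diagonals $SL\to SL\wedge SL$ therefore define a stable map $Y_+\to(S^{q\epsilon})^{\Sigma_2}$.

If we forget the action, shrinking the first suspension coordinate deforms the diagonal to $y\mapsto 0\wedge y$. A point of $L$ gives a path from $0$ to $\infty$, and hence a null homotopy of this map. By \eqref{eq:fixed} we obtain a lift $S(\zeta)_+\to(S^{l\epsilon})^{\Sigma_2}$. Let $h$ be its composite with the retraction.

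On a single fiber, these null homotopies differ from a fixed one by the suspension map $L\to\Omega SL$. So $h|L$ has degree $\pm1$ onto the bottom cell.
\end{proof}

If $\zeta$ is the product fibration with its standard trivialization, naturality shows that $u$ is pulled back from $S^l$.

\subsection{The test complex}
Let $\Gr$ be the Grassmannian of oriented $q$-planes in $\R^{q+\alpha}$. Let $\nu$ be its tautological bundle and $\xi$ the orthogonal complement, of rank $\alpha$.

We have $w_q(\nu)\ne0$. For $q$ even, pull back to the complement of the tautological line over $\CP^{q/2}$. For $q$ odd, take the product of that example over $\CP^{(q-3)/2}$ with the universal bundle over the $3$-skeleton of $BSO(3)$. Both bundles have complements of rank at most $5$.

Let $\Gamma_0$ be the $l$-skeleton of $\Gr$; it is simply connected. Choose a unit section $t$ of $\nu|\Gamma_0$. Some mod $2$ cellular $q$-cycle pairs nontrivially with $w_q$. Adding up its cells gives a map $(D^q,S^l)\to(\Gr,\Gamma_0)$. Identify $S^l$ with $A\subset F$, and let $b\colon A\to\Gamma_0$ be the boundary map. The disk trivializes $b^*\nu$ and $b^*\xi$. Since $w_q$ is the mod $2$ obstruction to extending $t$, we have
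\begin{equation}\label{eq:b}
b_*[A]=0\in H_l(\Gamma_0),\qquad b^*t\colon A\to S^l\ \text{ has odd degree.}
\end{equation}

Let $\Gamma=(A\times[0,1])\cup_b\Gamma_0$ be the mapping cylinder of $b$, and glue it to $F$ along $A=A\times 0$ to form $B=F\cup_A\Gamma$. Pull $\nu$, $\xi$ and $t$ back to $\Gamma$. Use the trivializations to extend $\nu$ and $\xi$ over $B$, as product bundles on $F$. Let $E\to B$ be the fiberwise one-point compactification of $\xi$. Regard $B$ as the section at infinity, and put $P=E|\Gamma_0$. Thus
\[
E=(F\times S^\alpha)\ \cup\ (A\times S^\alpha\times[0,1])\ \cup\ P .
\]
The \emph{test complex} is
\[
T=(F\times S^\alpha)\ \cup\ \big((A\vee S^\alpha)\times[0,1]\big)\ \cup\ P .
\]
It is simply connected and has dimension at most $\gamma+10$. The space $E$ is obtained from it by attaching one cell, along a map $s\colon S^\gamma\to T$. We pull $\nu$ back to $E$; in particular $s^*\nu$ is trivial. Let $\sigma\in H^\alpha(F\times S^\alpha)$ be the class pulled back from the generator for $S^\alpha$.

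\begin{prop}\label{prop:odd}
Let $\zeta$ be a rank $q$ spherical fibration over $T$ that is stably equivalent to $\nu$. Let $v\in H^\gamma(S(\zeta))$. Assume that $\Theta v=0$ and that $\pi_!v$ restricts to $\sigma$ on $F\times S^\alpha$. Then $v$ has nonzero image in $H^\gamma(S(s^*\zeta))\cong\F$.
\end{prop}

\begin{proof}
Replace $T$ by the homotopy equivalent space obtained from $E$ by deleting a small open ball from the last cell. Then $s$ is the boundary of this ball. Let $T_1=F\times S^\alpha$, and let $T_2$ be the part of $T$ lying over $\Gamma$. Their intersection is $A\times S^\alpha$.

Over $T_1$, the trivialization of $\nu$ gives a stable trivialization of $\zeta$. Let $u_1$ be the class provided by Lemma \ref{lem:hopf}. We claim that $\Theta u_1=0$. For $q\ge4$ this holds because $Q_iQ_j$ vanishes on the cohomology of $\RP^\infty$. For $q=3$ we have $\Sq^2x^2=\Sq^1x^3$, and $H^3(S(\zeta|T_1))=0$ because $T_1$ has no cohomology in degrees $1$ and $3$.

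By the Leray--Hirsch theorem, $v=u_1\sigma+y_1$ over $T_1$, with $y_1\in H^\gamma(T_1)$. Since $\Theta(u_1\sigma)=(\Theta u_1)\sigma=0$, we get $\Theta y_1=0$. Write $y_1=k\,\iota\sigma+y'$ with $k\in\F$ and $y'\in H^\gamma(F)$. Lemma \ref{lem:theta} forces $k=0$. Therefore
\begin{equation}\label{eq:y1}
\langle y_1,[A\times S^\alpha]\rangle=0 .
\end{equation}

Over $T_2$ the bundle $\nu$ has the section $t$, so $w_q(\zeta)=w_q(\nu)=0$ there. Choose a class $u_2\in H^l(S(\zeta|T_2))$ that is nonzero on the fibers, and write $v=u_2\,\pi_!v+y_2$ with $y_2\in H^\gamma(T_2)$. Over $A\times S^\alpha$, the class $u_1+u_2$ is pulled back from some $z\in H^l(A\times S^\alpha)$, and $y_1+y_2=z\sigma$.

We next show that $\langle z,[A]\rangle=1$. The space $\Gamma$ is homotopy equivalent to an $l$-complex and $G/G_q$ is $l$-connected. So over $\Gamma$ the stable equivalence comes from a fiber homotopy equivalence $S(\zeta)\simeq S(\nu)$. Use it to regard $t$ as a section of $S(\zeta|\Gamma)$. Over $A$, the class $u_1$ becomes the class on $A\times S^l$ pulled back from $S^l$. By \eqref{eq:b}, $\langle t^*u_1,[A]\rangle=1$. On the other hand $t^*u_2$ is defined on all of $\Gamma$, so \eqref{eq:b} gives $\langle t^*u_2,[A]\rangle=0$. Hence $\langle z,[A]\rangle=1$. Together with \eqref{eq:y1}, this yields
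\[
\langle y_2,[A\times S^\alpha]\rangle=1 .
\]

Finally, the punctured cylinder shows that $[s]+[A\times S^\alpha]$ is homologous in $T_2$ to the image of $[A\times S^\alpha\times1]$ in $H_\gamma(P)$. Under the Thom isomorphism $H_\gamma(P)\cong H_l(\Gamma_0)$ this image is $b_*[A]=0$. So $\langle y_2,[s]\rangle=1$. Since $s^*\pi_!v=0$ for degree reasons, the image of $v$ is $s^*y_2\neq0$.
\end{proof}

\begin{cor}\label{cor:odd}
Let $M$ be a closed connected smooth $m$-manifold, and let $T\to M$ be a map that pulls the stable normal bundle back to $\nu$. Let $a\in H^\alpha(M;\Z^w)$. Assume that, modulo $2$, the class $a$ restricts to $\sigma$ on $F\times S^\alpha$, and that $\Theta(Ua)=0$ in the normal Thom spectrum of $M$. Then the link of $S^\gamma\xrightarrow{s}T\to M$ is odd for every Poincar\'e embedding of $M$ in $S^n$.
\end{cor}

\begin{proof}
The fibration $\zeta$ of the embedding is stably equivalent to the normal bundle. The coboundary $H^i(C)\to H^{i+1}(M^\zeta)$ commutes with $\Theta$, takes $\hat a$ to $Ua$, and is injective for $0<i<n-1$. Hence $\Theta\hat a=0$. Apply Proposition \ref{prop:odd} to the pullback of $\hat a$.
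\end{proof}

\subsection{Realization}
Theorem \ref{thmC} follows from Corollary \ref{cor:odd} and the next result.

\begin{prop}\label{prop:M0}
There are a closed connected smooth $m$-manifold $M_0\subset S^n$, a map $T\to M_0$ and a class $a\in H^\alpha(M_0;\Z^w)$ such that
\begin{enumerate}
\item the normal bundle of $M_0$ pulls back to $\nu$ on $T$;
\item modulo $2$, the class $a$ restricts to $\sigma$ on $F\times S^\alpha$, and all Steenrod operations of positive degree vanish on $Ua$;
\item $H_{\gamma+\alpha}(M_0;\Q^w)=0$;
\item $\pi_1(M_0)$ is trivial if $q\ne4$, and is $\Z/2$ if $q=4$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $K=T\vee R$, where the wedge point lies in $B$. Extend $\nu$ over $K$ by $\eta\oplus\R$. We first define a map $\varphi\colon S(\nu)\to W=S^\gamma$.

Over $B\vee R$, let $\varphi$ be constant. Over $\Gamma_0$, the bundle $\xi\oplus t^\perp$ is stably trivial of rank $\gamma>l$, hence trivial. With $t$ as base point, $S(\nu|\Gamma_0)$ is the fiberwise compactification of $t^\perp$. Over $P$, let $\varphi$ be the fiberwise smash product
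\[
S^\xi\times_{\Gamma_0}S(\nu)\longrightarrow S^{\xi\oplus t^\perp}\cong\Gamma_0\times S^\gamma\longrightarrow S^\gamma .
\]
Over $F\times S^\alpha$, let $\varphi$ be the projection $F\times S^\alpha\times S^l\to S^\alpha\wedge S^l$. It remains to extend over $S^\alpha\times[0,1]$. The two ends give maps $S^\alpha\wedge S^l_+\to S^\gamma$ of degree $\pm1$. They are homotopic once we compose $\varphi$ over $P$ with a reflection, if necessary.

Let $X=D(\nu)\cup_\varphi W$. We claim that $T\to X$ is null homotopic. Its restrictions to $F\times S^\alpha$ and to $P$ are null homotopic, because over each of these spaces $S(\nu)$ has a section on which $\varphi$ is constant. The two null homotopies differ by a map $A\vee S^\alpha\to\Omega X$. If this map extends over $F\times S^\alpha$, we can alter the first null homotopy so that they agree. Since $\Omega X$ is a connected $H$-space, it suffices to show that every map $A\to\Omega X$ extends over $F$.

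We have $X/W=K^\nu$ and $\gamma>q$. So $X$ is $l$-connected, and $\pi_q(X)$ is generated by a fiber of the disk bundle over a point of $R$. Because $\varphi$ is constant over $R$, this generator $\Sigma A\to X$ extends over $R^{\eta\oplus\R}=\Sigma F$. Its multiples then extend too, and the claim follows.

Apply Proposition \ref{prop:browder} with $r=\gamma+10$ to obtain $M_0$. This gives (1) and (4). It gives (3) because $r<\gamma+\alpha<m-r$, by \eqref{eq:dims}. Define $a$ by letting $Ua$ be the pullback of a generator along
\[
M_0^{\nu}\to K^\nu=X/W\to\Sigma W=S^{\gamma+1}.
\]
Steenrod operations of positive degree vanish on this class. Up to sign, $a$ is pulled back from $\pi_!\varphi^*[S^\gamma]$, which restricts to $\sigma$ on $F\times S^\alpha$. This gives (2).
\end{proof}

\section{The manifolds $M_f$}\label{sec:Mf}

\subsection{Blocks}
Let $N=(S^\gamma\times S^\gamma)\,\#\,(S^\gamma\times S^\gamma)$, and let $e_1,e_1',e_2,e_2'$ be the standard hyperbolic basis of $\pi_\gamma(N)=H_\gamma(N;\Z)$. Since $\gamma$ is even, any $\chi\in H^\gamma(N;\Z)$ satisfies
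\begin{equation}\label{eq:square}
\langle\chi^2,[N]\rangle=2\big(\chi(e_1)\chi(e_1')+\chi(e_2)\chi(e_2')\big).
\end{equation}
Put $c=m-2\gamma$, and fix a point $*\in S^c$.

A \emph{port} in an $m$-manifold is an embedding of $S^\gamma\times D^{m-\gamma}$. Its \emph{core} is the restriction to $S^\gamma\times0$. To the system $\mathcal S_f$ we assign the following \emph{blocks}, each with disjoint ports labelled by variables.
\begin{itemize}
\item One copy of $M_0$. It has one port, labelled $z_0$, whose core represents $s$.
\item For each equation $z_i+z_j=z_k$, a copy of $N\times S^c$. It has ports labelled $z_i,z_j,z_k$, whose cores represent $e_1,\ e_2,\ e_1+e_2$.
\item For each equation $z_iz_j=z_0z_k$, a copy of $N\times S^c$. It has ports labelled $z_i,z_j,z_0,z_k$, whose cores represent $e_1,\ e_1',\ e_2,\ -e_2'$.
\item For each variable $z_i$, a copy of $S^\gamma\times S^{m-\gamma}$. For each port labelled $z_i$ above, it has a \emph{partner} port, whose core is of the form $S^\gamma\times\mathrm{pt}$.
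\end{itemize}
The ports exist because $2\gamma<m$ and the cores have stably trivial normal bundles. We choose the ports in $N\times S^c$ to miss $N\times*$ and to reverse orientation. We choose the partner ports to preserve orientation.

\subsection{Assembly}
Let $M_1$ be the disjoint union of the blocks. For each port and its partner, attach $S^\gamma\times D^{m-\gamma}\times[0,1]$ to the top of $M_1\times[0,1]$ along the two ports. The new top boundary $M_2$ is connected. Its fundamental group is the free product of $\pi_1(M_0)$ and the fundamental group of the gluing graph.

Represent a basis of the second factor by disjoint orientation-preserving circles that miss the copies of $N\times*$. Attach $2$-handles along them, with any framings. We obtain a cobordism $Z$ from $M_1$ to a closed connected manifold, and this manifold is $M_f$. By construction,
\begin{equation}\label{eq:Z}
\begin{gathered}
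(Z,M_1)\text{ has cells only in dimensions $1$, $2$ and $\gamma+1$,}\\
M_f\to Z\text{ is $(m-\gamma-1)$-connected.}
\end{gathered}
\end{equation}
Moreover $\pi_1(M_f)=\pi_1(M_0)$, and each $N\times*$ survives in $M_f$.

The block $M_0$ and its port depend only on $m$ and $q$, so they can be built into the algorithm. The same is true of the two kinds of equation block. The variable blocks are explicit. The remaining steps are gluings and surgeries on circles, read off from $\mathcal S_f$, and these are effective (cf.\ \cite{BHP}). Thus $M_f$ is computable from $f$.

\section{Proof of Theorem \ref{thmA}}\label{sec:A}

The implication (2)$\Rightarrow$(3) is trivial. A topological embedding of a PL manifold in codimension at least three can be approximated by a PL embedding \cite{Mi}, so (3)$\Rightarrow$(4). A regular neighborhood and its complement give (4)$\Rightarrow$(5). We prove the two remaining implications.

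\subsection{From an embedding to a solution}
Suppose that $M_f$ has a Poincar\'e embedding in $S^n$, with fibration $\zeta$ and complement $C$.

Extend the class $a$ of Proposition \ref{prop:M0} by zero to $M_1$. By \eqref{eq:Z} it extends to $H^\alpha(Z;\Z^w)$, and we restrict it to $M_f$. Links will be taken with respect to this class. All cores associated with a variable $z_i$ are freely homotopic in $Z$. By \eqref{eq:Z} they determine a single free homotopy class $S^\gamma\to M_f$. Let $\lambda_i\in\Z$ be its link.

\begin{lem}\label{lem:unit}
The integer $\lambda_0$ is odd.
\end{lem}

\begin{proof}
By \eqref{eq:Z} and \eqref{eq:dims}, the map $T\to M_0\subset Z$ deforms into $M_f$. The pullbacks of $a$ and of the stable normal bundle are unchanged.

Restriction $H^i(Z;\F)\to H^i(M_1;\F)$ is injective when $i>2$ and $i\ne\gamma+1=\alpha+q$. So in the normal Thom spectrum of $Z$, the class $Ua$ is killed by every operation whose degree is positive and less than $q$. The rightmost factor of $\Theta$ is such an operation: it has degree $2$, $1$ or $3$ according as $q=3$, $q=4$ or $q\ge5$. Hence $\Theta(Ua)=0$, and Corollary \ref{cor:odd} applies.
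\end{proof}

\begin{lem}\label{lem:square}
We have $\hat a^2=0$ in $H^{2\gamma}(C;\Q)$.
\end{lem}

\begin{proof}
Put $j=2\gamma-l=\gamma+\alpha$. By \eqref{eq:alex}, it is enough to show that $\pi_!(\hat a^2)$ vanishes on $H_j(M_f;\Q^w)$. By \eqref{eq:Z} and \eqref{eq:dims},
\[
H_j(M_f;\Q^w)\cong H_j(Z;\Q^w)\cong H_j(M_1;\Q^w).
\]
The block $M_0$ contributes nothing, by Proposition \ref{prop:M0}(3). The variable blocks contribute nothing, since $\gamma<j<m-\gamma$. As $\alpha<\gamma$ and $\alpha<c$, a block $N\times S^c$ contributes only when $c=j$, and then only the class of $S^c$.

So $H_j(M_f;\Q^w)$ is spanned by the classes of maps $g\colon S^j\to M_f$. For such a map the Gysin sequence gives $H^\gamma(S(g^*\zeta))=0$. Hence $\hat a$ pulls back to zero, and $g^*\pi_!(\hat a^2)=0$.
\end{proof}

Consider the block of an equation, and let $\chi\in H^\gamma(N;\Z)$ be the link of $N\times*\subset M_f$. By naturality, $\chi$ takes the value $\lambda_i$ on the class of a core labelled $z_i$. For an equation $z_i+z_j=z_k$ this gives $\lambda_i+\lambda_j=\lambda_k$.

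Since $H^q(N)=0$, the Euler class of $\zeta|N$ vanishes, so $H^*(N;\Q)$ injects into $H^*(S(\zeta|N);\Q)$. Lemma \ref{lem:square} then gives $\chi^2=0$. For an equation $z_iz_j=z_0z_k$, formula \eqref{eq:square} turns this into $\lambda_i\lambda_j=\lambda_0\lambda_k$.

Thus $(\lambda_i)$ solves $\mathcal S_f$, and $\lambda_0\ne0$ by Lemma \ref{lem:unit}. By Lemma \ref{lem:system}, $f$ has a rational zero. This proves (5)$\Rightarrow$(1).

\subsection{From a solution to an embedding}
Suppose that $f$ has a rational zero, and let $(z_i)$ be an integer solution of $\mathcal S_f$ with $z_0=1$. Let $C_0$ be the complement of an open tubular neighborhood of $M_0\subset S^n$. It is simply connected, since $q\ge3$.

The normal bundle of $M_0$ is trivial over the core of its port, because $s^*\nu$ is trivial. Choose a trivialization, and let $\mu\in\pi_\gamma(C_0)$ be the push-off of the core along the first vector.

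\begin{lem}\label{lem:N}
Let $\chi\in H^\gamma(N;\Z)$ satisfy $\chi^2=0$. Then $N$ embeds in the interior of $C_0$ with trivial normal bundle, inducing $e\mapsto\chi(e)\mu$ on $\pi_\gamma$. For finitely many such classes, the embeddings can be chosen disjoint.
\end{lem}

\begin{proof}
Every isometry of the intersection form of $N$ is induced by a diffeomorphism \cite[Thm.~2]{Kr}. We may therefore change $e_1,e_2$ by an element of $SL_2(\Z)$, and $e_1',e_2'$ by its inverse transpose, so that $\chi(e_2)=0$. Then $\chi(e_1)\chi(e_1')=0$ by \eqref{eq:square}. So in each summand $S^\gamma\times S^\gamma$, the class $\chi$ vanishes on one of the two factors.

If its value on the other factor is $d$, embed a sphere representing $d\mu$ in $C_0$. This sphere has a tubular neighborhood $S^\gamma\times\R^{n-\gamma}$, in which we embed the summand in the standard way, with trivial normal bundle. Now take the framed connected sum of the two summands along an arc. The image lies arbitrarily close to a union of two $\gamma$-spheres and an arc, so disjointness follows from general position.
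\end{proof}

For each equation, define $\chi$ by giving each core the value of its label; for a linear equation, also put $\chi(e_1')=\chi(e_2')=0$. Since $(z_i)$ is a solution, $\chi$ is well defined and $\chi^2=0$. Lemma \ref{lem:N} gives disjoint copies of $N$ in $C_0$. For each variable $z_i$, choose also an embedded sphere representing $z_i\mu$. By \eqref{eq:dims}, these spheres can be taken disjoint from each other and from the copies of $N$.

Take disjoint tubular neighborhoods $N\times D^{n-2\gamma}$ and $S^\gamma\times D^{n-\gamma}$. Embed the blocks $N\times S^c$ and $S^\gamma\times S^{m-\gamma}$ in them, using standard spheres of radius $1/2$. This embeds $M_1$ in $S^n$. Each new block has a normal framing whose first vector is radial.

Let $C_1$ be $C_0$ with the interiors of these neighborhoods removed. It is disjoint from $M_1$. The inclusion $C_1\to C_0$ is $(n-2\gamma-1)$-connected, and $n-2\gamma-1>\gamma$ by \eqref{eq:dims}. Push each core along its first normal vector until it reaches $C_1$. A core associated with $z_i$ then represents $z_i\mu$ in $C_0$. So the push-offs of a port and of its partner are homotopic in $C_1$. Since $2(\gamma+1)<n$, we can join all the pairs of cores by disjoint embedded cylinders $S^\gamma\times[0,1]$. These meet $M_1$ only at their ends, and leave it along the first normal vectors.

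At each end of a cylinder, the port and the other $l$ normal vectors together frame the normal bundle of the cylinder. The two framings differ by a map $S^\gamma\to O(n-\gamma-1)$. After reversing the last normal vector at one end if necessary, this map is null homotopic, because $\pi_\gamma(SO)=0$. So each cylinder thickens to an embedded $S^\gamma\times D^{m-\gamma}\times[0,1]$ that meets $M_1$ precisely in the two ports. Rounding corners, we obtain a smooth embedding of $M_2$.

Finally, each surgery circle has a normal vector field, and the complement of $M_2$ is simply connected. So the circles bound disjoint embedded disks whose interiors miss $M_2$. The $(m-1)$-frame used for a surgery extends over the normal bundle of the corresponding disk, because the Stiefel manifold of $(m-1)$-frames in $\R^{n-2}$ is $(q-2)$-connected. The surgeries can therefore be performed inside $S^n$. Hence $M_f$ embeds smoothly in $S^n$, and so in $\R^n$. This proves (1)$\Rightarrow$(2) and completes the proof of Theorem \ref{thmA}. \qed

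\end{document}
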